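\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\ii}{\mathfrak i}
\newcommand{\ee}{\mathfrak e}
\newcommand{\nn}{\mathfrak n}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\DL}{\mathrm{DL}}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hgt}{ht}

\title{Lower bounds for the Cayley distance function}
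\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The distance function of a Cayley automatic structure records how far a normal form, read as a path in the Cayley graph, ends from the element it represents. Berdinsky, Elder and Taback bounded it below by an unbounded function depending on the group, provided the group has super-quadratic Dehn function or is not finitely presented. They conjectured a linear lower bound for all non-automatic groups. We remove their hypotheses, showing that the distance function is at least logarithmic for every non-automatic group. We also prove their conjecture for groups of subexponential growth, for solvable linear groups over $\Q$ and for higher rank lamplighter groups. This settles both of the test cases they proposed, with sharp bounds. As a consequence, solvable automatic groups are virtually abelian, as conjectured by Thurston.
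\end{abstract}

\maketitle

\section{Introduction}

A group is Cayley automatic if its elements can be named by the words of a regular language in such a way that finite automata recognize right multiplication by the generators. These groups were introduced by Kharlampovich, Khoussainov and Miasnikov \cite{KKM}. They include the automatic groups of \cite{Ep}, where the name of an element must also spell a path to it in the Cayley graph. They also include many other groups, such as the finitely generated nilpotent groups of class two \cite{KKM} and the higher rank lamplighter groups \cite{BPT}.

Berdinsky and Trakuldit \cite{BT1} measured the difference between the two notions by the \emph{Cayley distance function}. Its value $h(n)$ is the greatest distance between an element and the endpoint of the path spelled by its name, over names of length at most $n$. They showed that a group is automatic if it has a structure with $h$ bounded. Following Berdinsky, Elder and Taback \cite{BET}, a group is \emph{$f$-separated} if the distance function of each of its Cayley automatic structures is coarsely bounded below by $f$ (Definition~\ref{def:sep}). Write $\ii(n)=n$ and $\ee(n)=e^n$.

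The two main theorems of \cite{BET} say the following about a Cayley automatic group $G$.
\begin{itemize}
\item If $G$ is finitely presented with super-quadratic Dehn function, then it is $\phi$-separated for some unbounded $\phi$ depending on $G$. One can take $\phi=\ii$ when the Dehn function is strongly-super-polynomial.
\item If $G$ is not finitely presented, then it is $\phi$-separated for a step function with $\phi(n)=n$ infinitely often. One can take $\phi=\ii$ when $G$ is dense, meaning that new relators appear at every scale.
\end{itemize}
It is conjectured there that every non-automatic Cayley automatic group is $\ii$-separated. The proofs of these theorems, like those of the related results in \cite[\S2]{BT2} and \cite{KB}, work by filling loops, and give no information when the Dehn function is quadratic. Two such families are singled out in \cite{BET} as test cases: the Heisenberg groups $H_{2k+1}$ with $k\geq2$, and the higher rank lamplighter groups.

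Our first theorem needs no hypothesis beyond non-automaticity, and its lower bound does not depend on the group.

\begin{restatable}[All groups]{theoremx}{ThmA}\label{thmA}
Every Cayley automatic group which is not automatic is $\log$-separated.
\end{restatable}

The second extends the step function bound of \cite{BET} to all dimensions. Together the two results cover every Cayley automatic group not of type $\mathrm F_\infty$.

\begin{restatable}[Finiteness properties]{theoremx}{ThmB}\label{thmB}
Let $G$ be a Cayley automatic group not of type $\FP_\infty$. Then $G$ is $\phi$-separated for a non-decreasing function $\phi$ with $\phi(n)=n$ for infinitely many $n$.
\end{restatable}

The next two theorems prove the conjecture for classes containing the two test families.

\begin{restatable}[Groups of subexponential growth]{theoremx}{ThmC}\label{thmC}
Let $G$ be a Cayley automatic group which is not virtually abelian. If $G$ has subexponential growth, then it is $\ii$-separated. If $G$ is virtually nilpotent, then it is $\ee$-separated.
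\end{restatable}

For nilpotent groups of class two, $\ee$ is also an upper bound \cite[\S4]{BT2}, so this is sharp for all Heisenberg groups. The lower bound previously known for $H_3$ was $n^{1/3}$ \cite{BT1}, with an exponential bound under an extra assumption on the structure \cite[Theorem 5.1]{BT2}. Theorem~\ref{thmC} also answers the question on groups of polynomial growth asked in \cite[\S1]{BT2}.

\begin{restatable}[Solvable groups]{theoremx}{ThmD}\label{thmD}
A Cayley automatic group $G$ is $\ii$-separated in each of the following cases.
\begin{enumerate}
\item $G$ is quasi-isometric to a Diestel--Leader graph $\DL_k(q)$ with $k,q\geq2$.
\item $G$ is a virtually solvable subgroup of $\GL_N(\Q)$ and is not virtually abelian.
\end{enumerate}
\end{restatable}

Case (1) contains the higher rank lamplighter groups, for which a linear distance function is attained \cite[\S1]{BET}. Case (2) settles the conjecture for all virtually polycyclic groups. Combining Theorems~\ref{thmB} and~\ref{thmD} with a theorem of Kropholler gives the following.

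\begin{corollaryx}\label{corE}
Let $G$ be an elementary amenable Cayley automatic group which is not virtually abelian. Then $G$ is $\phi$-separated for a non-decreasing function $\phi$ with $\phi(n)=n$ for infinitely many $n$. In particular, every elementary amenable automatic group is virtually abelian.
\end{corollaryx}

For solvable groups the last statement is a conjecture of Thurston, recorded as open in Rees's survey \cite[\S2.3.1]{Rees}. Harkins \cite{Har} proved it for polycyclic groups, and Groves and Hermiller \cite{GH} reduced it to a class of nilpotent-by-abelian groups and treated the nilpotent-by-cyclic ones. We do not prove the conjecture of \cite{BET} in general.

Section~\ref{sec:prelim} fixes notation. Theorem~\ref{thmA} is proved in Section~\ref{sec:log} by linear algebra. In Section~\ref{sec:fill} we relate $h$ to fillings of cycles and deduce Theorem~\ref{thmB}. Section~\ref{sec:growth} contains the proof of Theorem~\ref{thmC}. In Section~\ref{sec:perf} we introduce perforated groups, which are used in Section~\ref{sec:solv} to prove Theorem~\ref{thmD} and the corollary. Two algebraic lemmas are deferred to Appendix~\ref{app}.

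\section{Cayley automatic structures and distance functions}\label{sec:prelim}

A \emph{generating set} for $G$ is a finite alphabet $S$ whose letters represent the elements of a symmetric generating subset of $G$, possibly with repetitions. We write $\pi\colon S^*\to G$ for evaluation, $d$ for the word metric, $|g|=d(1,g)$, and $B(g,n)$ for a closed ball, with $B(n)=B(1,n)$. The prefix of length $t$ of a word $w$ is $w(t)$, where $w(t)=w$ if $t>|w|$.

Automata are deterministic and complete. A relation $R\subseteq S^*\times S^*$ is \emph{regular} if some automaton, reading pairs of symbols, accepts exactly the pairs $(u\$^a,v\$^b)$ of words of equal length with $(u,v)\in R$. Here $\$$ is a padding symbol. Regular relations are closed under composition and inversion.

\begin{definition}
A \emph{Cayley automatic structure} $(S,L,\psi)$ on $G$ consists of a generating set $S$, a regular language $L\subseteq S^*$ and a bijection $\psi\colon L\to G$ such that
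\[R_g=\{(u,v)\in L\times L\mid \psi(u)g=\psi(v)\}\]
is regular for each $g\in S$, and hence for each $g\in G$. The structure is \emph{automatic} if $\psi=\pi|_L$.
\end{definition}

Taking the alphabet of $L$ to be a generating set loses no generality \cite[\S2]{BET}.

\begin{definition}\label{def:sep}
The \emph{Cayley distance function} of $(S,L,\psi)$ is
\[h(n)=\max\{d(\pi(w),\psi(w))\mid w\in L,\ |w|\leq n\},\]
with $\max\emptyset=0$. Write $f\preceq h$ if there are positive integers $K,M$ with $f(n)\leq Kh(Mn)$ for all large $n$. A Cayley automatic group is \emph{$f$-separated} if $f\preceq h$ for each of its Cayley automatic structures.
\end{definition}

Given a structure, $m$ denotes an integer which bounds the number of states of automata for $L$ and for the relations $R_s$, $s\in S$. We increase it when convenient.

\begin{lemma}\label{lem:basic}
For suitable $m$ and some $m_0\in\N$ the following hold.
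\begin{enumerate}
\item $|w|\leq m|\psi(w)|+m_0$ for all $w\in L$.
\item If $s\in S$ and $(u,v)\in R_s$, then $d(\pi(u(t)),\pi(v(t)))\leq 2h(t+m)+2m+1$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[Lemma 3.1]{BET}. For (2), which is essentially \cite[Theorem 2.1]{BT2}, stop the automaton for $R_s$ after $t$ symbols and follow a shortest path to an accept state. This gives $(u',v')\in R_s$, where $u'$ and $v'$ extend $u(t)$ and $v(t)$ by at most $m$ letters. Now pass from $\pi(u(t))$ to $\pi(v(t))$ through $\pi(u')$, $\psi(u')$, $\psi(v')$ and $\pi(v')$.
\end{proof}

\section{Separating all non-automatic groups from automatic groups}\label{sec:log}

Fix a structure $(S,L,\psi)$ on $G$ and an automaton for $L$. For each state from which an accept state can be reached, choose a shortest word leading to one. If $p$ is a prefix of a word of $L$, let $\overline p\in L$ be $p$ followed by the word chosen for the state that $p$ reaches. Thus $|\overline p|\leq|p|+m$, and $\overline p=p$ when $p\in L$.

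Let $P$ be the regular language of non-empty prefixes of words of $L$. For $pa\in P$ with $a\in S$, define the \emph{increment}
\[\inc(pa)=\psi(\overline p)^{-1}\psi(\overline{pa}),\]
and for $g\in G$ put $P_g=\{p\in P\mid\inc(p)=g\}$. Since $d(\pi(\overline p),\pi(\overline{pa}))\leq2m+1$, we have
\begin{equation}\label{eq:inc}
|\inc(p)|\leq 2h(|p|+m)+2m+1\qquad(p\in P).
\end{equation}

The relations $R_-=\{(pa,\overline p)\mid pa\in P,\ a\in S\}$ and $R_+=\{(\overline p,p)\mid p\in P\}$ are regular. Increase $m$ to bound the sizes of automata for $P$, $R_-$ and $R_+$. If $g=s_1\cdots s_k$ with $s_i\in S$, then a word $p$ lies in $P_g$ exactly when there are words $w_0,\dots,w_k$ with
\begin{equation}\label{eq:chain}
(p,w_0)\in R_-,\qquad (w_{i-1},w_i)\in R_{s_i}\quad(1\leq i\leq k),\qquad (w_k,p)\in R_+.
\end{equation}
In particular $P_g$ is regular. Note that $p$ determines $w_0$, and each $w_{i-1}$ determines $w_i$, so \eqref{eq:chain} has at most one solution for a given $p$.

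\begin{lemma}\label{lem:finite}
If $\inc$ takes only finitely many values, then $G$ is automatic.
\end{lemma}

\begin{proof}
Let $I$ be the set of values, and let the letter $(a,g)\in S\times I$ represent $g$. For $w=a_1\cdots a_n\in L$ put
\[\widehat w=(a_1,\inc(w(1)))\,(a_2,\inc(w(2)))\cdots(a_n,\inc(w(n))).\]
Running automata for $L$ and for the finitely many $P_g$ in parallel shows that the injective map $w\mapsto\widehat w$ has a regular graph. So its image $\widehat L$ is regular. The increments telescope, giving $\pi(\widehat w)=g_0^{-1}\psi(w)$, where $g_0$ is the value of $\psi(\overline p)$ at the empty word $p$. Hence $\pi\colon\widehat L\to G$ is a bijection, and $\pi(\widehat u)g=\pi(\widehat v)$ if and only if $(u,v)\in R_g$. This is a regular condition on $(\widehat u,\widehat v)$ for every $g$. After adjoining formal inverses to $S\times I$ we have an automatic structure.
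\end{proof}

So a non-automatic group has arbitrarily long increments, and we must find them at short words. The tool is the following form of a classical argument of Sch\"utzenberger \cite{Sch}. Its use for unambiguous automata, which is what the uniqueness in \eqref{eq:chain} provides, is also well known; see \cite{SH}.

For $f\colon S^*\to\Q$, let $\rk f$ be the rank of the infinite matrix $(f(xy))_{x,y\in S^*}$. Clearly $\rk(f\pm f')\leq\rk f+\rk f'$.

\begin{lemma}\label{lem:short}
If $f\neq0$, then $f(w)\neq0$ for some word $w$ with $|w|<\rk f$.
\end{lemma}

\begin{proof}
Let $a_1\cdots a_n$ be a shortest word on which $f$ is non-zero. The submatrix with entries $f(a_1\cdots a_i\,a_{j+1}\cdots a_n)$, for $0\leq i,j\leq n$, vanishes for $i<j$ and has non-zero diagonal entries. Its rank is $n+1$.
\end{proof}

\begin{lemma}\label{lem:rank}
The indicator function of $P_g$ satisfies $\rk\mathbf 1_{P_g}\leq m^{|g|+2}$.
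\end{lemma}

\begin{proof}
Take $k=|g|$ and run the $k+2$ automata for the relations in \eqref{eq:chain} in parallel on padded words. There are at most $m^{k+2}$ tuples $\mathbf q$ of states.

For $x\in S^*$, let $\alpha(x,\mathbf q)$ be the number of ways to choose the first $|x|$ symbols of the padded words $w_0,\dots,w_k$ so that the automata reach $\mathbf q$, when $p$ begins with $x$. For $y\in S^*$, let $\beta(\mathbf q,y)=1$ if the remaining symbols can be chosen so that all the automata accept starting from $\mathbf q$, when the rest of $p$ is $y$. Otherwise let $\beta(\mathbf q,y)=0$.

Then $\sum_{\mathbf q}\alpha(x,\mathbf q)\beta(\mathbf q,y)$ counts the choices of initial symbols which extend to a solution of \eqref{eq:chain} with $p=xy$. By uniqueness this number is $\mathbf 1_{P_g}(xy)$. So the matrix of $\mathbf 1_{P_g}$ is a sum of at most $m^{k+2}$ matrices of rank at most one.
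\end{proof}

\ThmA*

\begin{proof}
Fix any structure on the group. The languages $P_g$ are disjoint, so for $k\geq1$
\[f_k=\mathbf 1_P-\sum_{|g|\leq k}\mathbf 1_{P_g}\]
is the indicator function of $\{p\in P\mid|\inc(p)|>k\}$. It is non-zero by Lemma~\ref{lem:finite}. The matrix of $\mathbf 1_P$ has at most $m$ distinct rows, so Lemma~\ref{lem:rank} gives
\[\rk f_k\leq m+(|S|+1)^km^{k+2}\leq C^k\]
for an integer $C\geq2$ independent of $k$. By Lemma~\ref{lem:short} there is $p\in P$ with $|p|<C^k$ and $|\inc(p)|>k$. Now \eqref{eq:inc} gives $2h(C^k+m)+2m+1>k$. Taking $k=\lfloor\log_C(n-m)\rfloor$ we obtain
\[h(n)\geq\tfrac12\lfloor\log_C(n-m)\rfloor-m\]
for all large $n$.
\end{proof}

\section{Finiteness properties and fillings of cycles}\label{sec:fill}

A \emph{$j$-simplex} in a metric space $X$ is any tuple $(x_0,\dots,x_j)\in X^{j+1}$. Finite integer combinations of $j$-simplices form the chain group $C_j(X)$, with the usual boundary map $\partial$. The \emph{vertices} of a chain are those of the simplices occurring in it, and its \emph{mesh} is the largest diameter of such a simplex. A chain \emph{lies in} a set if its vertices do. Any map of spaces acts on chains vertex by vertex.

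We use two standard constructions for a cycle $z$ of positive dimension. Placing a point $x$ in front of each simplex gives the \emph{cone} $x*z$, with $\partial(x*z)=z$. For maps $f,f'\colon X\to Y$, the formula
\[(x_0,\dots,x_j)\mapsto\sum_i(-1)^i(fx_0,\dots,fx_i,f'x_i,\dots,f'x_j)\]
sends $z$ to a \emph{prism} with boundary $f'z-fz$. If $f$ sends each simplex of $z$ to one of diameter at most $a$, and $d(fx,f'x)\leq b$ for each vertex $x$ of $z$, then the prism has mesh at most $a+2b$.

The next proposition extends the filling of loops in \cite[Proposition 3.2]{BET} to all dimensions, by coning along normal forms as in \cite{Al} and \cite[Chapter 10]{Ep}.

\begin{proposition}\label{prop:fill}
Give $G$ any word metric, and let $h$ be the distance function of a Cayley automatic structure on $G$. There is $C\in\N$ such that, for all integers $j,r,n\geq1$, each $j$-cycle in $B(n)$ with mesh at most $r$ and $V$ vertices bounds a chain in $B(Cn)$ with mesh at most $Cr(h(Cn)+1)$ and at most $CnV$ vertices.
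\end{proposition}

\begin{proof}
Word metrics are bi-Lipschitz equivalent, so we may use that of the structure. Let $z$ be the cycle, and put $T=mn+m_0$ and $\eta=2h(T+m)+2m+1$. For $g\in G$ with normal form $w=\psi^{-1}(g)$, define $\kappa_t(g)=\pi(w(t))$ for $0\leq t\leq T$, and $\kappa_{T+1}(g)=g$.

Let $0\leq t\leq T$. By Lemma~\ref{lem:basic}(2), $\kappa_t$ is $\eta$-Lipschitz. By Lemma~\ref{lem:basic}(1), the normal form of any $g\in B(n)$ has length at most $T$, so $d(\kappa_tg,\kappa_{t+1}g)\leq\eta$. The sum of the prisms on $z$ for the pairs $(\kappa_t,\kappa_{t+1})$ therefore has mesh at most $(r+2)\eta$, and its boundary is $z-\kappa_0z$. Since $\kappa_0$ is constant with value $1$, adding $1*\kappa_0z$ gives a chain with boundary $z$ and the same bound on the mesh. It lies in $B(T)$ and has at most $(T+2)V$ vertices.
\end{proof}

Brown's criterion \cite{Br}, applied to Rips complexes, says that a finitely generated group is of type $\FP_\infty$ if for all $i,s\geq1$ there is $s'$ such that each $i$-cycle of mesh at most $s$ bounds a chain of mesh at most $s'$. We combine it with repeated subdivision, a method familiar from the study of asymptotic cones \cite{Ri}.

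\begin{proposition}\label{prop:notFP}
Let $G$ be a finitely generated group not of type $\FP_\infty$. There are integers $j,K\geq1$ and $\epsilon>0$ with the following property. For each integer $A\geq1$ there are arbitrarily large $n$ for which some $j$-cycle of mesh at most $K$ in $B(n)$ bounds no chain of mesh at most $\epsilon n$ in $B(An)$.
\end{proposition}

\begin{proof}
Consider the following statement.
\begin{itemize}
\item[$(*_j)$] There are an integer $K\geq1$ and a chain map $\theta\colon C_i(G)\to C_i(G)$, defined for $i\leq j$ and equal to the identity for $i=0$, such that for each simplex $\sigma=(g_0,\dots,g_i)$ the chain $\theta\sigma$ has mesh at most $K$ and lies in $B(g_0,K(\diam\sigma+1))$.
\end{itemize}
Replacing $1$-simplices by geodesics proves $(*_1)$.

Given $\theta$ as in $(*_j)$, define $D=0$ on $C_0(G)$ and then inductively $D\sigma=g_0*(\theta\sigma-\sigma-D\partial\sigma)$. Then $\partial D+D\partial=\theta-\mathrm{id}$. Each vertex of $D\sigma$ is a vertex of $\theta\tau$ for some face $\tau$ of $\sigma$. Hence, if $z$ is a cycle of dimension at most $j$ and mesh at most $s$, then $\theta z-z=\partial Dz$, where $Dz$ has mesh at most $s^*=s+2K(s+1)$ and lies within $s^*$ of the vertices of $z$.

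Suppose $(*_j)$ held for every $j$. Given an $i$-cycle $z$ of mesh at most $s$, use $(*_{i+1})$ to write $z=\partial(\theta(1*z)-Dz)$. This filling has mesh at most $s^*$, so Brown's criterion would make $G$ of type $\FP_\infty$. We may therefore fix $j\geq1$ such that $(*_j)$ holds, with data $K$ and $\theta$, and $(*_{j+1})$ fails. Put $\epsilon=1/(8K)$.

Suppose the conclusion fails for some $A$, so that the fillings in the statement exist for all $n\geq n_0$. We may assume $n_0\geq\max\{4K,K^*\}$. We claim that for all $g$ and $n$, each $j$-cycle $z$ of mesh at most $K$ in $B(g,n)$ bounds a chain of mesh at most $2n_0$ in $B(g,2An)$.

We use induction on $n$. For $n<n_0$ take $g*z$. For $n\geq n_0$, translation gives a chain $c=\sum c_\tau\tau$ of mesh at most $\epsilon n$ in $B(g,An)$ with $\partial c=z$. Then
\[z=\sum c_\tau\,\theta\partial\tau-\partial Dz.\]
Each $\theta\partial\tau$ is a cycle of mesh at most $K$ lying within $\epsilon n+K(\epsilon n+1)\leq n/2$ of the first vertex of $\tau$. By induction it bounds a chain of mesh at most $2n_0$ within $An$ of that vertex, and so in $B(g,2An)$. The chain $Dz$ has mesh at most $n_0$ and lies in $B(g,2n)$. The claim follows.

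For each $(j+1)$-simplex $\sigma$, define $\theta\sigma$ to be the filling of $\theta\partial\sigma$ supplied by the claim. This proves $(*_{j+1})$ with a larger constant, a contradiction.
\end{proof}

\ThmB*

\begin{proof}
Fix a word metric on $G$. Choose $n_1<n_2<\cdots$ so that $n_i$ satisfies Proposition~\ref{prop:notFP} with $A=i$, and put $\phi(n)=n_i$ for $n_i\leq n<n_{i+1}$. No Cayley automatic structure is involved in this choice.

Now take any structure, with constant $C$ from Proposition~\ref{prop:fill}. For $i\geq C$ the two propositions give $\epsilon n_i<CK(h(Cn_i)+1)$. As $h$ is non-decreasing, $\epsilon\phi(n)<CK(h(Cn)+1)$ for all large $n$. Since $\phi$ is unbounded, $\phi\preceq h$.
\end{proof}

\section{Separating groups of subexponential growth from automatic groups}\label{sec:growth}

A regular language is \emph{sparse} if it is a finite union of languages $x_0y_1^*x_1\cdots y_t^*x_t$, where the $x_i$ are words and the $y_i$ are non-empty words. A regular language which is not sparse has, for some $\mu>1$ and all large $n$, at least $\mu^n$ words of length at most $n$; see \cite{SYZS}.

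Berdinsky and Trakuldit \cite[\S4]{BT2} observed that a structure on a virtually nilpotent group with polynomially bounded $h$ has a sparse language. We show that sparse languages only occur for virtually abelian groups. For other structures presented over sparse languages, see \cite{Bar,Bl}.

\begin{proposition}\label{prop:sparse}
If $G$ has a Cayley automatic structure $(S,L,\psi)$ with $L$ sparse, then $G$ is virtually abelian.
\end{proposition}

\begin{proof}
We may assume $G$ is infinite. It acts freely on $L$ by $u\cdot g=\psi^{-1}(\psi(u)g)$.

Let $\ell$ be a common multiple of the lengths of all the words $y_i$ in a description of $L$. Pad each $w\in L$ with infinitely many symbols $\$$ and cut it into blocks $w_1,w_2,\dots$ of length $\ell\,m!$. Call a block \emph{flat} if it is the $m!$-th power of a word. The $m!$-th power of a self-map of a set with at most $m$ elements is idempotent. So for $s\in S$ and $(u,v)\in R_s$, each of the following operations produces another pair in $R_s$:
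\begin{itemize}
\item duplicating the $j$-th block of both words, if $u_j$ and $v_j$ are flat;
\item deleting the $j$-th block of both words, if $u_j=u_{j+1}$ and $v_j=v_{j+1}$ are flat.
\end{itemize}

Call $j\geq0$ a \emph{break} of $w$ unless $j\geq1$ and $w_j=w_{j+1}$ is flat. Consecutive blocks inside a power of some $y_i$, or inside the padding, are flat and equal. So there is a bound $b$ on the number of breaks of a word of $L$.

\smallskip
\emph{Step 1. If $v=u\cdot s$ with $s\in S$, then each break of either word is within $b$ of a break of the other.}

Suppose $j$ is a break of $v$ and $u$ has no break in $[j-b,j+b]$. Then $j>b$, and there are $j_1\in[j-b,j-1]$ and $j_2\in[j+1,j+b]$ which are not breaks of $v$. Delete block $j_2$ and duplicate block $j_1$ in both words. This leaves $u$ unchanged. It changes $v$, because the breaks of $v$ between $j_1$ and $j_2$ move one place to the right while the others stay fixed. This is impossible, as $R_s$ is the graph of a function. The other half follows by using $s^{-1}$.

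\smallskip
If $a<a'$ are consecutive breaks, call $w_{a+1}\cdots w_{a'}$ a \emph{run} of length $a'-a$. Let $k\geq1$ be the largest integer such that, for every $M$, some word of $L$ has $k$ runs of length at least $M$. Fix $M\geq2$ such that no word has $k+1$ runs of length at least $M$, and call runs of length at least $M$ \emph{long}.

A word $u\in L$ is \emph{generic} if it has $k$ long runs. In that case let $\nu(u)\in\N^k$ list their lengths, and let the \emph{type} of $u$ be its sequence of runs with these $k$ lengths forgotten. There are finitely many types, and $u$ is determined by its type and $\nu(u)$. For $\mathbf a\in\N^k$, let $u+\mathbf a$ be obtained by lengthening the $i$-th long run by $a_i\geq0$ blocks.

\smallskip
\emph{Step 2. If $u$ is generic and $\min\nu(u)\geq M+2b|g|$, then $u\cdot g$ is generic, $\min\nu(u\cdot g)\geq\min\nu(u)-2b|g|$, and}
\begin{equation}\label{eq:commute}
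(u+\mathbf a)\cdot g=u\cdot g+\mathbf a\qquad(\mathbf a\in\N^k).
\end{equation}

By induction it suffices to treat $g\in S$. Put $v=u\cdot g$, and consider a long run of $u$ between breaks $a<a'$. By Step~1, blocks $a+b+1,\dots,a'-b$ of $v$ belong to a single run, which is long. Also by Step~1, $v$ has a break in $[a'-b,a'+b]$, so different long runs of $u$ give different long runs of $v$. Hence $v$ is generic, the bound on $\nu(v)$ holds, and the $i$-th long runs of $u$ and $v$ overlap. Duplicating blocks in these overlaps gives \eqref{eq:commute}.

\smallskip
\emph{Step 3. A subgroup of finite index in $G$ embeds in $\Z^k$.}

Let $\Theta$ be the set of types realized by generic words with $\min\nu$ arbitrarily large. It is finite and non-empty. For $\tau\in\Theta$ and $g\in G$, choose $u$ of type $\tau$ with $\min\nu(u)\geq M+2b|g|$. Let $\tau\cdot g$ be the type of $u\cdot g$, and put $c(\tau,g)=\nu(u\cdot g)-\nu(u)$. Any two choices of $u$ have a common lengthening, so by \eqref{eq:commute} neither definition depends on the choice. By Step~2, $\tau\cdot g\in\Theta$.

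Taking $\min\nu(u)$ large shows that this is an action of $G$ on $\Theta$, and that $c(\tau,gg')=c(\tau,g)+c(\tau\cdot g,g')$. The stabilizer of $\tau$ has finite index, and $c(\tau,\cdot)$ restricts to a homomorphism from it to $\Z^k$. An element of the kernel fixes a word $u$, and so is trivial.
\end{proof}

\ThmC*

\begin{proof}
Take any structure on $G$. By Proposition~\ref{prop:sparse} its language is not sparse. The injection $\psi$ sends words of length at most $n$ into $B(n+h(n))$, so for some $\mu>1$ and all large $n$,
\[\mu^n\leq|B(n+h(n))|.\]
If $G$ has subexponential growth, this forces $h(n)/n\to\infty$. If $G$ is virtually nilpotent, then $|B(n)|\leq n^C$ for some $C$ and all large $n$. Then $h(n)\geq\mu^{n/C}-n$ for all large $n$, and so $\ee\preceq h$.
\end{proof}

\section{Perforated groups}\label{sec:perf}

To obtain a linear bound at every scale, we need cycles which are hard to fill at every scale. The following notion plays the part that density plays in \cite{BET}.

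\begin{definition}
A metric space with a base point is \emph{perforated} if there are $j,C\geq1$ and $\epsilon>0$ such that for all large $n$ there is a $j$-cycle $z_n$ with these properties:
\begin{itemize}
\item $z_n$ has mesh at most $C$, has at most $n^C$ vertices, and lies within $Cn$ of the base point;
\item $z_n$ bounds no chain with mesh at most $\epsilon n$ and at most $e^{\epsilon n}$ vertices.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:perf}
Being perforated is a quasi-isometry invariant. A perforated Cayley automatic group is $\ii$-separated.
\end{lemma}

\begin{proof}
Let $f$ be a quasi-isometry with quasi-inverse $f'$. The cycles $fz_n$ have the first property with a larger $C$. If $fz_n=\partial c$, then $z_n$ bounds the sum of $f'c$ and the prism on $z_n$ for $(f'f,\mathrm{id})$. That prism has bounded mesh and at most $2n^C$ vertices. So the cycles $fz_n$ have the second property with a smaller $\epsilon$.

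Given a Cayley automatic structure, Proposition~\ref{prop:fill} fills $z_n$ with polynomially many vertices and mesh at most $C'(h(C'n)+1)$, for some constant $C'$. Hence $C'(h(C'n)+1)>\epsilon n$ for all large $n$.
\end{proof}

Our cycles are sums of copies of a simplex. They are modelled on the spheres in horospheres that are used to study filling and finiteness properties; compare \cite[Chapter 10]{Ep}, \cite{Bux} and \cite{BNW}.

Let $k\geq2$, and let $\Delta$ be an oriented, triangulated $(k-1)$-simplex with facets $\Delta_1,\dots,\Delta_k$. Order the vertex set $\Delta^0$ of the triangulation. Let $[\Delta]$ be the sum of the top-dimensional simplices, written as increasing tuples and signed by orientation. Then $\partial[\Delta]=\sum_i\pm[\Delta_i]$.

\begin{lemma}\label{lem:sperner}
Let $\varphi_x\colon\Delta^0\to X$ be finitely many maps, and suppose that $\sum_x\xi_x\varphi_x[\Delta]=\partial c$ with $\xi_x\in\Z$. Suppose each vertex of $c$ and each point of each $\varphi_x(\Delta^0)$ has a colour in $\{1,\dots,k\}$ and a label, so that
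\begin{enumerate}
\item vertices of one simplex of $c$ with the same colour have the same label;
\item no point of $\varphi_x(\Delta^0\cap\Delta_i)$ has colour $i$;
\item all points of $\varphi_x(\Delta^0)$ with colour $i$ have the same label $l_i(x)$.
\end{enumerate}
Then for each tuple $(l_1,\dots,l_k)$, the sum of the $\xi_x$ with $(l_1(x),\dots,l_k(x))=(l_1,\dots,l_k)$ is zero.
\end{lemma}

\begin{proof}
Define a cochain $\omega$ on $(k-1)$-simplices with coloured vertices. If every colour $i$ occurs, and does so with label $l_i$, its value is the sign of the permutation formed by the colours. Otherwise its value is zero.

Let $\tau$ be a simplex of $c$. If $\tau$ misses a colour, then $\omega$ vanishes on all its faces. Otherwise exactly two vertices share a colour, and by (1) they share a label. The two faces obtained by omitting one of them make opposite contributions to $\omega(\partial\tau)$, and the other faces make none. Thus $\omega(\partial c)=0$.

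By (2), each $\varphi_x$ induces a Sperner colouring of $\Delta$. The oriented form of Sperner's lemma says that the signed number of fully coloured simplices is $\pm1$, with the sign independent of the colouring. By (3), $\omega(\varphi_x[\Delta])$ equals this sign if $l_i(x)=l_i$ for all $i$, and is zero otherwise.
\end{proof}

Let $T_q$ be the $(q+1)$-regular tree with a height function $\hgt$, for which each vertex has one parent one level lower and $q$ children one level higher. The vertices of $\DL_k(q)$ are the tuples $(v_1,\dots,v_k)$ of vertices of $T_q$ whose heights sum to zero. Two tuples are adjacent if they differ in exactly two coordinates, each by an edge. The higher rank lamplighter groups have these graphs as Cayley graphs \cite{BNW,BPT}.

\begin{proposition}\label{prop:DL}
For $k,q\geq2$ the graph $\DL_k(q)$ is perforated.
\end{proposition}

\begin{proof}
Take the base point $(o,\dots,o)$, where $\hgt(o)=0$. From the ancestor of $o$ at height $-n$, choose two rays $\gamma_0,\gamma_1$ of increasing height with different first edges, with $\gamma_0$ passing through $o$. Let $\Delta=\{a\in\R_{\geq0}^k\mid\sum a_i=kn\}$, with $\Delta_i=\{a_i=0\}$. Give it the standard triangulation, whose vertices are the integer points and whose simplices have diameter bounded in terms of $k$. For $x\in\{0,1\}^k$ put
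\[\varphi_x(a)=(\gamma_{x_1}(a_1),\dots,\gamma_{x_k}(a_k)),\qquad z_n=\sum_x(-1)^{x_1+\dots+x_k}\varphi_x[\Delta].\]
On $\Delta_i$ the map $\varphi_x$ does not depend on $x_i$, so $z_n$ is a cycle.

We have $d(\varphi_x(a),\varphi_x(a'))\leq\frac12\sum|a_i-a_i'|$. The image of $\varphi_{(0,\dots,0)}$ contains the base point, and the images of $\varphi_x$ and $\varphi_{x'}$ meet when $x,x'$ differ in one coordinate. So $z_n$ has bounded mesh and $O(n^{k-1})$ vertices, and lies within $O(n)$ of the base point.

Colour $(v_1,\dots,v_k)$ by the least $i$ with $\hgt(v_i)\geq0$, and label it by the ancestor of $v_i$ at height $1-n$. Vertices with the same colour and different labels are at least $2n$ apart. If $z_n$ bounded a chain of mesh at most $n$, Lemma~\ref{lem:sperner} would apply with $l_i(x)=\gamma_{x_i}(1)$. These labels determine $x$, so its conclusion would read $\pm1=0$.
\end{proof}

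\section{Separating solvable groups from automatic groups}\label{sec:solv}

Call $\Gamma\leq\GL_N(\Q)$ \emph{triangular} if it is conjugate over $\overline\Q$ to a group of upper triangular matrices. Its unipotent elements then form a normal subgroup $\Gamma_u$ with abelian quotient, and the $\Q$-span $\nn(\Gamma)$ of $\log\Gamma_u$ is a nilpotent Lie algebra. We use standard facts about lattices in nilpotent Lie groups \cite[Chapter 5]{CG} and about word metrics on compactly generated groups \cite[Chapter 4]{CH}.

In the next proof, $k$ absolute values of a number field replace the $k$ trees of Proposition~\ref{prop:DL}. The alternating sum over $\{0,1\}^k$ is replaced by an element of the group ring of a nilpotent group.

\begin{proposition}\label{prop:solv}
A finitely generated virtually solvable subgroup $G$ of $\GL_N(\Q)$ is either virtually nilpotent or perforated.
\end{proposition}

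\begin{proof}
Assume $G$ is not virtually nilpotent. By Lemma~\ref{lem:perf} we may pass to subgroups of finite index. So assume that $G$ is torsion-free with connected Zariski closure, and hence triangular by the Lie--Kolchin theorem. By Lemma~\ref{lem:alg}(2) we may also assume that $G=G_uQ$, where $Q$ is finitely generated and nilpotent with connected Zariski closure.

Put $\nn=\nn(G)$. Lemma~\ref{lem:alg}(1) gives a number field $F$, a non-trivial homomorphism $\lambda\colon G\to F^\times$ which is trivial on $G_u$, and a linear surjection $b\colon\nn\to F$ with
\[b([\nn,\nn])=0,\qquad b(gXg^{-1})=\lambda(g)b(X).\]
The action on the quotient $F$ of $\nn$ extends to the connected Zariski closure of $G$. Being non-trivial, $\lambda(G)$ is therefore infinite.

\smallskip
\emph{Step 1. Height functions.}

For a place $w$ of $F$, let $|\cdot|_w$ extend the usual real or $p$-adic absolute value of $\Q$, and put $\chi_w=\log|\lambda|_w\colon G\to\R$. Only finitely many $\chi_w$ are non-zero. Some are, by Kronecker's theorem, since $\lambda(G)$ contains an element of infinite order. By the product formula the non-zero ones satisfy a linear relation with positive coefficients. Choose a minimal non-empty subfamily $\chi_1,\dots,\chi_k$ satisfying such a relation,
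\begin{equation}\label{eq:relation}
c_1\chi_1+\dots+c_k\chi_k=0,\qquad c_i>0.
\end{equation}
Then $k\geq2$. Every linear relation among the $\chi_i$ is a multiple of \eqref{eq:relation}, since otherwise we could subtract a multiple of it from \eqref{eq:relation} to obtain a shorter positive relation. It follows that the $\chi_i$ are distinct on $Q$, and that the image of $Q$ under $\chi=(\chi_1,\dots,\chi_k)$ spans the hyperplane $W=\{y\in\R^k\mid\sum c_iy_i=0\}$. Let $F_i$ be the completion of $F$ at the place defining $\chi_i$, and let $v_i$ be the place of $\Q$ below it.

\smallskip
\emph{Step 2. A locally compact group containing $G$.}

Choose a finite set of primes which includes the finite $v_i$ and all primes dividing denominators of entries of elements of $G$. Let $\A_f$ be the product of the corresponding fields $\Q_p$, and put $\A=\R\times\A_f$. Then $G$ is discrete in $\GL_N(\A)$. Let $U_\infty=\exp(\nn\otimes\R)$, and let $U_f$ be the closure of $G_u$ in $\GL_N(\A_f)$. The group $U=U_\infty\times U_f$ is nilpotent and normalized by $G$. Put $H=UG=UQ$.

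Every element of $G_u$ has a positive power in $\Lambda=G_u\cap\GL_N(\Z)$, so $\log\Lambda$ spans $\nn$. Hence $\Lambda$ is a cocompact lattice in $U_\infty$, and it contains the exponential of a full additive lattice in $\nn$. Its closure $\overline\Lambda$ in $U_f$ is therefore compact and open in $\exp(\nn\otimes\A_f)$. So $U_f$ is open there too, and $U_f=G_u\overline\Lambda$.

Choose a compact set $\Omega$ with $U_\infty=\Lambda\Omega$. Then $U=G_u(\Omega\times\overline\Lambda)$ and $H=G(\Omega\times\overline\Lambda)$. Thus $H$ is closed in $\GL_N(\A)$ and contains $G$ as a cocompact lattice. Give $H$ the word metric for a symmetric generating set made of a compact subset of $U$ and a finite generating set of $Q$. Compact subsets of $H$ are bounded, and $H$ is quasi-isometric to $G$. It suffices to show that $H$ is perforated.

The map $b$ extends to a $\Q_{v_i}$-linear surjection $\nn\otimes\Q_{v_i}\to F_i$. Composing with the projection gives $b_i\colon\nn\otimes\A\to F_i$. For $u\in U$ and $q\in Q$ define
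\[\lambda(uq)=\lambda(q),\qquad\chi_i(uq)=\chi_i(q),\qquad\beta_i(uq)=b_i(\log u).\]
These are well defined provided that the homomorphism $b\circ\log$ vanishes on $U\cap Q=Q_u$. To see this, pick $t\in Q$ with $\lambda(t)\neq1$. Replacing $u\in Q_u$ by $tut^{-1}u^{-1}$ multiplies $b(\log u)$ by $\lambda(t)-1$, and repeating the replacement eventually gives the identity because $Q$ is nilpotent.

Relation \eqref{eq:relation} holds on $H$, and $\beta_i(gg')=\beta_i(g)+\lambda(g)\beta_i(g')$. As $\beta_i$ and $\chi_i$ are bounded on the generating set, $|\beta_i(g)|\leq e^{C_0|g|}$ for some constant $C_0$. Consequently
\begin{equation}\label{eq:beta}
\chi_i(g)\leq0\quad\Longrightarrow\quad|\beta_i(g')-\beta_i(g)|\leq e^{C_0d(g,g')}\quad\text{for all }g'\in H.
\end{equation}

\smallskip
\emph{Step 3. Contracted vectors.}

We find $X_i\in\nn\otimes\Q_{v_i}$ and a constant $C_1$ such that $b_i(X_i)\neq0$, $b_j(X_i)=0$ for $j\neq i$, and
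\begin{equation}\label{eq:contract}
\|q^{-1}X_iq\|\leq C_1(1+|q|_Q)^{C_1}e^{-\chi_i(q)}\qquad(q\in Q).
\end{equation}
Here $|q|_Q$ is word length in $Q$.

The Zariski closure of $Q$ is connected and nilpotent, so it is the direct product of a torus and a unipotent group. Over a finite Galois extension of $\Q_{v_i}$, the space $\nn$ thus splits into subspaces on which $Q$ acts by a character $\mu$ times a unipotent representation. Collect the summands according to the homomorphism $\alpha=\log|\mu|$. This grouping is Galois invariant, so it gives a decomposition $\nn\otimes\Q_{v_i}=\bigoplus_\alpha\nn_\alpha$.

Unipotent representations grow polynomially, so each $X\in\nn_\alpha$ satisfies a bound \eqref{eq:contract} with $\alpha$ in place of $\chi_i$. Since $|b_j(q^{-1}Xq)|=e^{-\chi_j(q)}|b_j(X)|$ for all $q$, the map $b_j$ vanishes on $\nn_\alpha$ unless $\alpha=\chi_j$. As $b_i$ is surjective, we can choose $X_i\in\nn_{\chi_i}$ with $b_i(X_i)\neq0$, and this vector has the required properties.

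\smallskip
\emph{Step 4. A large simplex in $Q$.}

From now on $n$ is large, and implied constants do not depend on $n$. Let
\[\Delta=\{y\in W\mid y_i\leq n\text{ for all }i\},\qquad\Delta_i=\{y\in\Delta\mid y_i=n\}.\]
This is a $(k-1)$-simplex of diameter $O(n)$ containing $0$.

The group $Q$ is a cocompact lattice in its real Mal'cev completion $Q_\R$, to which $\chi$ extends. Give $Q_\R$ a left-invariant Riemannian metric. Choose $t_1,\dots,t_{k-1}\in Q$ whose images form a basis of $W$, and define a section of $\chi$ by
\[\sigma\Big(\sum a_j\chi(t_j)\Big)=t_1^{a_1}\cdots t_{k-1}^{a_{k-1}}.\]
Then $\sigma(\Delta)$ lies within $O(n)$ of the identity. The left logarithmic derivative of $\sigma$ is polynomial, so the Lipschitz constant of $\sigma|_\Delta$ is bounded by a polynomial in $n$. We can therefore triangulate $\Delta$ with polynomially many vertices so that the image of each simplex has diameter at most $1$.

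For $y\in\Delta^0$, let $q(y)\in Q$ be a nearest lattice point to $\sigma(y)$. Then
\[|q(y)|_Q=O(n),\qquad\chi(q(y))=y+O(1),\]
and $d(q(y),q(y'))=O(1)$ when $y$ and $y'$ are adjacent.

Choose $s_i\in\Q_{v_i}$ with $\log|s_i|=n/2+O(1)$, and put $u_i=\exp(s_iX_i)$, with all other components in $\GL_N(\A)$ trivial. Then $u_i\in U$. This is clear if $v_i$ is real. Otherwise it holds because $U_f$ is open and normalized by $Q$, while by \eqref{eq:contract} suitable $Q$-conjugates of $u_i$ tend to the identity.

If $y\in\Delta^0\cap\Delta_i$, then \eqref{eq:contract} bounds $\|q(y)^{-1}s_iX_iq(y)\|$ by a polynomial in $n$ times $e^{-n/2}$. So $q(y)^{-1}u_iq(y)$ lies in a fixed compact subset of $H$, and
\begin{equation}\label{eq:short}
|q(y)^{-1}u_iq(y)|=O(1)\qquad(y\in\Delta^0\cap\Delta_i).
\end{equation}
In particular $|u_i|=O(n)$.

\smallskip
\emph{Step 5. The cycle.}

Let $E$ be the free nilpotent group of class $N$ on $x_1,\dots,x_k$. Let $e_i\colon E\to\Z$ be the exponent sum of $x_i$, and define $\rho\colon E\to U$ by $\rho(x_i)=u_i$. By Lemma~\ref{lem:ore}, applied to the set of conjugates of the $x_i$, there is an element
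\[\xi=\sum_x\xi_xx\in\bigcap_{i=1}^k\Z E\,(x_i-1)\]
which is a product of conjugates of the elements $x_i-1$. It does not depend on $n$, and it has two properties.
\begin{itemize}
\item[(a)] The coefficients of $\xi$ sum to zero over each coset $x\langle x_i\rangle$.
\item[(b)] The image of $\xi$ in the integral domain $\Z[E/[E,E]]=\Z[\Z^k]$ is non-zero.
\end{itemize}

Let $Y$ be the support of $\xi$. For $I\subseteq\{1,\dots,k\}$ put $E_I=\langle x_i\mid i\in I\rangle$. In each coset $xE_I$ meeting $Y$, choose a representative $r_I(x)\in Y$. For $y\in\Delta^0$ let $I(y)=\{i\mid y\in\Delta_i\}$. Define
\[\varphi_x(y)=\rho(r_{I(y)}(x))\,q(y)\quad(x\in Y),\qquad z_n=\sum_{x\in Y}\xi_x\varphi_x[\Delta].\]
On $\Delta_i$ the map $\varphi_x$ depends only on $x\langle x_i\rangle$, so $z_n$ is a cycle by (a).

The element $x^{-1}r_{I(y)}(x)$ is a word of bounded length in the $x_i^{\pm1}$ with $i\in I(y)$. By \eqref{eq:short}, $\varphi_x(y)$ is therefore at bounded distance from $\rho(x)q(y)$. Hence $z_n$ has bounded mesh and polynomially many vertices, and lies within $O(n)$ of the identity.

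\smallskip
\emph{Step 6. The cycle is hard to fill.}

Fix $\epsilon>0$ with $(C_0+1)\epsilon<1/2$. Suppose $z_n=\partial c$, where $c$ has mesh at most $\epsilon n$ and at most $e^{\epsilon n}$ vertices. Colour $g\in H$ by the least $i$ with $\chi_i(g)\leq0$, which exists by \eqref{eq:relation}. On $\Delta_i$ we have $\chi_i(\varphi_x(y))=n+O(1)>0$, so condition (2) of Lemma~\ref{lem:sperner} holds. Thus if $\varphi_x(y)$ has colour $i$, then $i\notin I(y)$, and Step~3 gives
\begin{equation}\label{eq:label}
\beta_i(\varphi_x(y))=e_i(r_{I(y)}(x))\,\beta_i(u_i)=e_i(x)\,\beta_i(u_i).
\end{equation}

Let $Z_i\subset F_i$ consist of the values of $\beta_i$ at the vertices of $c$, together with the points $e_i(x)\beta_i(u_i)$ for $x\in Y$. Make $Z_i$ a graph by joining points at distance at most $e^{C_0\epsilon n}$. Label a point $g$ of colour $i$ by the component of $Z_i$ containing $\beta_i(g)$. Conditions (1) and (3) of Lemma~\ref{lem:sperner} follow from \eqref{eq:beta} and \eqref{eq:label}.

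Each component of $Z_i$ has diameter at most $(e^{\epsilon n}+|Y|)e^{C_0\epsilon n}=o(e^{n/2})$ in $F_i$. On the other hand $\beta_i(u_i)=s_ib_i(X_i)$ and $Y$ is fixed, so distinct points $e_i(x)\beta_i(u_i)$ are at least a positive constant times $e^{n/2}$ apart. For large $n$, then, $l_i(x)=l_i(x')$ if and only if $e_i(x)=e_i(x')$. Lemma~\ref{lem:sperner} now says that the image of $\xi$ in $\Z[\Z^k]$ is zero, contrary to (b).
\end{proof}

\ThmD*

\begin{proof}
Case (1) follows from Proposition~\ref{prop:DL} and Lemma~\ref{lem:perf}. In case (2), apply Theorem~\ref{thmC} if $G$ is virtually nilpotent. Otherwise apply Proposition~\ref{prop:solv} and Lemma~\ref{lem:perf}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corE}]
If $G$ is not of type $\FP_\infty$, apply Theorem~\ref{thmB}. An elementary amenable group of type $\FP_\infty$ is constructible and virtually solvable; see \cite{Kr} and \cite[Theorem 1.1]{KMN}. Such a group has a subgroup of finite index which is torsion-free and solvable of finite rank \cite{BB}. A finitely generated torsion-free solvable group of finite rank has a faithful finite-dimensional representation over $\Q$ \cite{We}. Inducing this representation to $G$, we can apply Theorem~\ref{thmD}(2) and take $\phi=\ii$.

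For the last statement, an automatic structure has $h=0$, so an automatic group is not $\phi$-separated for any unbounded $\phi$.
\end{proof}

\section{Conclusion}

By Theorem~\ref{thmA}, the distance functions of non-automatic groups cannot come arbitrarily close to a constant, whatever the Dehn function. The gap between $\log n$ and the conjectured bound $n$ remains open in general. Any counterexample to the conjecture of \cite{BET} has exponential growth and is not perforated. A non-automatic group with a structure satisfying $h(n)=o(n)$ must in addition be of type $\mathrm F_\infty$, and cannot be elementary amenable.

The logarithm arises because both the number of increments of length at most $k$ and the bound in Lemma~\ref{lem:rank} are exponential in $k$. That argument uses the evaluation map $\pi$ only through \eqref{eq:inc}, so there may be room to improve it by combining it with the geometry of Section~\ref{sec:fill}.

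\appendix
\section{Two algebraic lemmas}\label{app}

The first lemma is standard. Its second part is a case of the known existence of nilpotent near supplements in solvable groups of finite rank; see \cite[Chapter 10]{LR}.

\begin{lemma}\label{lem:alg}
Let $\Gamma\leq\GL_N(\Q)$ be finitely generated and triangular, and put $\nn=\nn(\Gamma)$.
\begin{enumerate}
\item If $\Gamma$ is not nilpotent, there are a number field $F$, a non-trivial homomorphism $\lambda\colon\Gamma\to F^\times$ trivial on $\Gamma_u$, and a $\Q$-linear surjection $b\colon\nn\to F$ vanishing on $[\nn,\nn]$, such that $b(gXg^{-1})=\lambda(g)b(X)$.
\item There is a finitely generated nilpotent subgroup $Q$ such that $\Gamma_uQ$ has finite index in $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The abelian group $\Gamma/\Gamma_u$ acts on $V=\nn/[\nn,\nn]$. Suppose it acts trivially on every composition factor. The lower central quotients of $\nn$ are quotients of tensor powers of $V$, so they have the same property. Then $\nn$ has a series of invariant ideals with trivial action on the successive quotients. Exponentiating gives a series of $\Gamma_u$ centralized by $\Gamma$, so $\Gamma$ is nilpotent.

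Hence some composition factor of $V$ has non-trivial action. The algebra generated by the action is commutative and finite-dimensional, so it is a product of local rings. The factor is therefore a quotient of $V$, and is isomorphic to a residue field $F$ of this algebra. This gives $b$ and $\lambda$.

(2) Among finitely generated subgroups $Q$ with $\Gamma_uQ$ of finite index, choose one with $\dim\nn(Q)$ least. Suppose $Q$ is not nilpotent, apply (1) to it, and pick $t\in Q$ with $\lambda(t)\neq1$. Let $M$ and $J$ be the image and kernel of the homomorphism $b\circ\log\colon Q_u\to F$. Then $J$ is normal in $Q$, and we identify $Q_u/J$ with $M$.

The number $1-\lambda(t)$ is a root of an integer polynomial with constant term $a\neq0$, so $(1-\lambda(t))M\supseteq aM$. This subgroup has finite index in $M$, because $M$ is torsion-free abelian of finite rank. Hence the coset $Mt$ in $Q/J$ splits into finitely many orbits under conjugation by $M$. As $Q/Q_u$ is abelian, $Q/J$ permutes these orbits. The stabilizer of the orbit of $t$ is $MZ$, where $Z$ is the centralizer of $t$. So $MZ$ has finite index in $Q/J$, and $M\cap Z$ is trivial.

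The preimage $Q_1$ of $Z$ thus has $\Gamma_uQ_1$ of finite index and $\nn(Q_1)\subseteq\ker b$. Choose a finitely generated subgroup of $Q_1$ with the same image in the finitely generated abelian group $\Gamma/\Gamma_u$. It contradicts the choice of $Q$.
\end{proof}

The second lemma is an Ore condition for nilpotent group rings.

\begin{lemma}\label{lem:ore}
Let $E$ be a nilpotent group, let $X\subseteq E$ be invariant under conjugation, and let $\Sigma\subseteq\Z E$ be the set of finite products of elements $x-1$ with $x\in X$. For any $\sigma_1,\dots,\sigma_k\in\Sigma$, the set $\Sigma$ meets $\bigcap_i\Z E\,\sigma_i$.
\end{lemma}

\begin{proof}
It suffices to prove:
\begin{itemize}
\item[$(\dagger)$] for all $\eta\in\Z E$ and $\sigma\in\Sigma$ there is $\zeta\in\Sigma$ with $\zeta\eta\in\Z E\,\sigma$.
\end{itemize}
Indeed, if $\eta\in\Sigma$ is a common left multiple of $\sigma_1,\dots,\sigma_{i-1}$ and $\sigma=\sigma_i$, then $\zeta\eta\in\Sigma$ is a common left multiple of $\sigma_1,\dots,\sigma_i$.

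We prove $(\dagger)$ by induction on the class of $E$. If $E$ is abelian, take $\zeta=\sigma$. In general, if $\zeta\eta=\eta'\sigma$ and $\zeta'\eta'=\eta''\sigma'$, then $\zeta'\zeta\eta=\eta''\sigma'\sigma$. So we may assume $\sigma=x-1$ with $x\in X$.

The normal closure $E'$ of $x$ lies in $\langle x\rangle[E,E]$, and so has smaller class than $E$. Apply the lemma to $E'$ and the set of $E$-conjugates of $x$. We obtain $\zeta\in\Sigma$ such that, for each $g$ in the support of $\eta$, there is $\eta_g\in\Z E'$ with $\zeta=\eta_g(gxg^{-1}-1)$. Then $\zeta g=\eta_g\,g\,(x-1)$ for each such $g$, and so $\zeta\eta\in\Z E\,(x-1)$.
\end{proof}

\end{document}
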